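\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\ka}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
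\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Schr\"odinger maps and geometric mKdV on the circle]
{Sharp unconditional well-posedness for Schr\"odinger maps and the geometric modified KdV equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Schr\"odinger and complex-valued modified Korteweg-de Vries (mKdV) equations on the circle in their gauge-invariant form, as flows of maps into the sphere or a complex Grassmannian. Our main result is that the Schr\"odinger map equation is globally well-posed in the scaling-critical space $H^{1/2}$, for data of any size, and that the solution is unique among all distributional solutions in $L^2_tH^{1/2}_x$. We prove the same for the geometric mKdV equation in $H^1$, which corresponds to $L^2$ for the complex-valued mKdV equation. Both exponents are sharp. In contrast, we answer a question of Chapouto (2020) by showing that unconditional uniqueness fails for the second renormalized mKdV equation in the Fourier-Lebesgue spaces $\FL^{s,p}(\T)$ whenever $s<1-\frac1p$.
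\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The modified KdV equation and Schr\"odinger maps}
Our starting point is the complex-valued modified Korteweg-de Vries equation (mKdV) on $\T=\R/(2\pi\Z)$,
\begin{equation}\label{mkdv}
\dt u+\dx^3u=\pm|u|^2\dx u,
\end{equation}
where the sign `$-$' is the focusing one. It belongs to the integrable hierarchy of the cubic Schr\"odinger equation (NLS). At low regularity its behavior is governed by two conserved quantities:
\[
\text{Mass: }\ \mu(u)=\sum_{n\in\Z}|\ft u(n)|^2,\qquad
\text{Momentum: }\ P(u)=\sum_{n\in\Z}n|\ft u(n)|^2 .
\]
Chapouto \cite{Ch1,Ch2} showed that infinite momentum, which may occur outside $H^{1/2}(\T)$, makes \eqref{mkdv} ill-posed through an infinitely fast rotation of the phase. She removed this rotation by passing to the second renormalized equation (mKdV2)
\begin{equation}\label{mkdv2}
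\dt u+\dx^3u=\pm\mathcal N(u),\qquad \mathcal N(u)=|u|^2\dx u-\mu(u)\dx u-iP(u)u.
\end{equation}
For rough $u$, the nonlinearity is defined by
\begin{equation}\label{series}
\ft{\mathcal N(u)}(n)=\sum_{\substack{n=n_1-n_2+n_3\\ (n_1-n_2)(n_3-n_2)(n_1+n_3)\ne0}} in_1\,\ft u(n_1)\overline{\ft u(n_2)}\,\ft u(n_3)\;-\;in|\ft u(n)|^2\ft u(n).
\end{equation}
Let $\FL^{s,p}(\T)$ be the space with norm $\|\jb n^s\ft u(n)\|_{\ell^p_n}$. It is proved in \cite{Ch2} that \eqref{mkdv2} is globally well-posed in $\FL^{s,p}(\T)$ for $s\ge\frac12$ and $1\le p<\infty$, with uniqueness in an auxiliary class. Two questions are raised in \cite[Remark 1.3]{Ch2}. How far can the regularity be lowered if the solution map is only required to be continuous? Does uniqueness hold unconditionally, that is, without an auxiliary class?

For \eqref{mkdv2} itself, the second question has a negative answer in $\FL^{1/2,p}(\T)$ for every $p>2$.

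\begin{theorem}\label{th:mkdv2}
{\rm(i)} For either sign, \eqref{mkdv2} has a non-zero solution which vanishes for $t\notin(0,1)$ and belongs to $C(\R;\FL^{s,p}(\T))$ for all $1\le p\le\infty$ and $s<1-\frac1p$. For this solution the series \eqref{series} converges absolutely in $C(\R;\FL^{-4,1}(\T))$, and the Duhamel formulation holds.

{\rm(ii)} For the focusing sign, solutions of \eqref{mkdv2} in $C([0,T];H^\sigma(\T))$, $\sigma>\frac12$, are determined by their initial data. In particular, unconditional uniqueness holds in $\FL^{s,p}(\T)$ for $p\ge2$ and $s>1-\frac1p$.
\end{theorem}

The main purpose of this paper is to show that both questions have a complete answer once the phase is factored out rather than renormalized. The quotient is given by the Hasimoto transformation \cite{Ha}. For $u\in L^2(\T)$, set
\begin{equation}\label{hasimoto}
U=\frac1{\sqrt6}\begin{pmatrix}0&u\\-\overline u&0\end{pmatrix},\quad \dx g=Ug,\quad g(0)=I,\qquad S[u]=g^{-1}\sigma_3\,g,
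\end{equation}
where $\sigma_3=\mathrm{diag}(1,-1)$. The map $S[u]$ has one more derivative than $u$, and a change of the phase of $u$ only conjugates $S[u]$ by a constant matrix. It takes values in the sphere $\mathbb S^2$, which is the case $d=2$, $k=1$ of the Grassmannian
\[
\G=\{S\in\C^{d\times d}:\ S=S^*,\ S^2=I,\ \tr S=2k-d\},\qquad 1\le k<d.
\]
Moreover, with $h=g(2\pi)$,
\begin{equation}\label{twist}
S(x+2\pi)=h^{-1}S(x)h.
\end{equation}
From now on we fix $d$, $k$ and a unitary matrix $h$. We write $H^s(\T;\G)$ for the set of $\G$-valued maps in $H^s_{\rm loc}(\R)$ which satisfy \eqref{twist}. The choice $h=I$ gives ordinary periodic maps.

Modulo the phase, the focusing NLS and mKdV equations become
\begin{align}
\dt S&=-i\,\dx(S\,\dx S),\label{SM}\\
\dt S&=-\dx\big(\dx^2S+\tfrac32S(\dx S)^2\big).\label{GM}
\end{align}
Equation \eqref{SM} is the \emph{Schr\"odinger map equation}. For the sphere it is the Heisenberg ferromagnet $\dt\mathbf s=\mathbf s\times\dx^2\mathbf s$, which governs the tangent vector of a vortex filament. We call \eqref{GM} the \emph{geometric mKdV equation}; it accounts for axial flow in the filament \cite{FM}. Higher Grassmannians correspond to the vector and matrix versions of NLS and mKdV \cite{TU}. Both equations have a scaling symmetry which acts on the data by $S\mapsto S(\ld\,\cdot)$, so the critical space is $H^{1/2}$. Our main result reaches this space.

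\begin{theorem}\label{th:SM}
The Schr\"odinger map equation \eqref{SM} is unconditionally globally well-posed in $H^{1/2}(\T;\G)$. More precisely:

{\rm(i)} For every $S_0\in H^{1/2}(\T;\G)$ there is a solution $S\in C(\R;H^{1/2}(\T;\G))$ with $S(0)=S_0$. Every weak solution in $L^2_{\rm loc}(\mathcal I;H^{1/2}(\T;\G))$ with this initial datum, on an interval $\mathcal I\ni0$, coincides with $S$.

{\rm(ii)} For $\frac12\le s\le1$, the map $(t,S_0)\mapsto S(t)$ is continuous from $\R\times H^s(\T;\G)$ to $H^s(\T;\G)$. The union of the orbits issued from a compact subset of $H^s(\T;\G)$ is precompact in $H^s(\T;\G)$.
\end{theorem}

Weak solutions are solutions in the sense of distributions; see Definition~\ref{def:weak}. They are not assumed to be limits of smooth solutions or to satisfy any conservation law. The same proof applies to the third order flow.

\begin{theorem}\label{th:GM}
For the geometric mKdV equation \eqref{GM}, part {\rm(i)} of Theorem~\ref{th:SM} holds with $H^1$ in place of $H^{1/2}$, and part {\rm(ii)} holds with $s=1$. The energy $\|\dx S\|_{L^2}^2$ is conserved.
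\end{theorem}

\begin{remark}
(i) Both exponents are sharp for the sphere. Jerrard-Smets \cite{JS} constructed smooth periodic solutions of \eqref{SM} whose data converge weakly in $H^{1/2}$ to a smooth map, but which do not converge in distributions to the corresponding solution. Thus \eqref{SM} is ill-posed in $H^s$ for $s<\frac12$. For \eqref{GM} with $s<1$, see Remark~\ref{rm:sharp}.

(ii) Theorem~\ref{th:GM} applies to $S[u_0]$ for every $u_0\in L^2(\T)$, whatever its momentum. This includes all the data considered in \cite{Ch1,Ch2}. The map $S(t)$ determines $u(t)$ up to a constant phase.

(iii) The bound on $\sup_t\|S(t)\|_{H^{1/2}}$ is uniform on compact sets of data. We do not claim that it depends only on the norm. We also do not treat non-compact targets, which correspond to the defocusing sign.
\end{remark}

Let us compare these results with earlier work. For Schr\"odinger maps in one dimension, global smooth solutions and global weak solutions of finite energy go back to Sulem-Sulem-Bardos \cite{SSB}; see Terng-Uhlenbeck \cite{TU} for Grassmannians and Rodnianski-Rubinstein-Staffilani \cite{RRS} for other targets. Chang-Shatah-Uhlenbeck \cite{CSU} and Nahmod-Shatah-Vega-Zeng \cite{NSVZ} used the Hasimoto transformation to treat finite energy data on the line through the $L^2$ theory of NLS. On the circle, NLS is well-posed in $L^2$ \cite{Bo} and unconditionally so in $H^{1/6}$ \cite{GKO}. These spaces correspond to maps in $H^1$ and $H^{7/6}$. Below $L^2(\T)$, NLS has no solutions unless its phase is renormalized \cite{GO}.

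The closest work to Theorem~\ref{th:SM} is that of Jerrard-Smets \cite{JS}. They considered weak solutions in $L^\infty_tH^{1/2}_x$ and estimated their distance, modulo translations, to a \emph{regular} solution. To our knowledge, the uniqueness of two rough solutions was open even in the energy class $L^\infty_tH^1_x$, and well-posedness in $H^{1/2}$ was open even for small data. Special solutions of critical regularity, with jump discontinuities, were constructed by Banica-Vega \cite{BV}.

Smooth solutions of third order geometric flows were studied by Onodera \cite{On}. The real-valued mKdV equation is well-posed in $L^2(\T)$ \cite{KT,Fo}, and unconditional uniqueness was proved in $H^{1/2}(\T)$ by Kwon-Oh \cite{KO} and in $H^{1/3}(\T)$ by Molinet-Pilod-Vento \cite{MPV}. On the line, Harrop-Griffiths-Killip-Vi\c san \cite{HKV} proved well-posedness of NLS and of the complex-valued mKdV equation in $H^s(\R)$ for $s>-\frac12$. For the unknown $u$, well-posedness fails at the critical exponent $s=-\frac12$.

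\subsection{Outline of the strategy}
We use the method of commuting flows of Killip-Vi\c san \cite{KV}, applied to the spectral problem of Takhtajan \cite{Ta},
\begin{equation}\label{lax}
\dx\psi=\tfrac\ld2S\psi.
\end{equation}
This problem contains no derivative of $S$. The argument has three main points.

The first is compactness at the critical regularity. Following an idea of Killip-Vi\c san-Zhang \cite{KVZ} and Koch-Tataru \cite{KoT}, we look for coercive spectral invariants. Here we obtain them without any series expansion. For $\ld=\ka>0$, the defect in the growth of $k$-dimensional volumes under \eqref{lax} is exactly $\frac\ka8\|S-N\|_{L^2}^2$, where $N$ is a $\G$-valued regularization of $S$ at the scale $\ka^{-1}$. This quantity controls the frequencies of $S$ above $\ka$ \emph{without any smallness assumption}. Consequently, isospectral sets are compact in $H^{1/2}$.

The second point is the construction of flows $\Psi^\ka$ which are smooth on $L^2$, preserve the spectrum and commute with the equation. Their vector fields converge in distributions to that of the equation, uniformly on isospectral sets.

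The third point gives unconditional uniqueness. The method of commuting flows normally compares smooth solutions. We apply $\Psi^\ka$ to an arbitrary \emph{weak} solution. The gradient of $S\mapsto\jb{\Psi^\ka_\tau S,\phi}$ turns out to have one more derivative than $S$, and this is just enough for it to be a test function in the weak formulation. We may therefore differentiate $\Psi^\ka_{T-t}S(t)$ in $t$, and we find that every weak solution satisfies
\[
S(T)=\lim_{\ka\to\infty}\Psi^\ka_TS(0).
\]

Theorem~\ref{th:mkdv2}(i) is independent of this argument. It follows the scheme of Christ \cite{Chr}, in which the error of an approximate solution is cancelled by interactions of much higher frequencies.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains the function spaces, the notion of solution and basic facts on \eqref{lax}. In Section~\ref{sec:cons} we prove that isospectral sets are compact and that weak solutions remain in them. The regularized flows are studied in Section~\ref{sec:flows}. Theorems~\ref{th:SM} and~\ref{th:GM} are proved in Section~\ref{sec:main}, and Theorem~\ref{th:mkdv2} in Section~\ref{sec:mkdv2}.

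\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and function spaces}
We treat the two equations together, with $m=1$ for \eqref{SM} and $m=2$ for \eqref{GM}. The Hilbert-Schmidt norm of a matrix is denoted by $|\cdot|$. A function $F:\R\to\C^{d\times d}$ is \emph{twisted} if it satisfies \eqref{twist}. Products and adjoints of twisted functions are twisted, and $|F|$ and $\tr F$ are periodic. Until Section~\ref{sec:mkdv2}, all function spaces consist of twisted functions, with norms taken over one period. We use the bilinear pairing
\[
\jb{F,G}=\int_0^{2\pi}\tr(FG)\,dx.
\]
It is an inner product on the real Hilbert space $\HH$ of Hermitian elements of $L^2$.

Diagonalizing $h$ gives an orthogonal expansion $F=\sum_\xi F_\xi$ with $\dx F_\xi=i\xi F_\xi$, where $\xi$ runs over finitely many translates of $\Z$. We set $\|F\|_{H^s}^2=\sum_\xi(1+\xi^2)^s\|F_\xi\|_{L^2}^2$ and
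\[
\A=H^{m/2}\cap L^\infty,\qquad \A^1=\{F:\ F,\dx F\in\A\}.
\]
We recall the standard estimates
\begin{gather*}
\|FG\|_{H^{m/2}}\les\|F\|_{H^{m/2}}\|G\|_{L^\infty}+\|F\|_{L^\infty}\|G\|_{H^{m/2}},\\
\|FG\|_{H^{m/2}}+\|GF\|_{H^{m/2}}\les\|F\|_{H^1}\|G\|_{H^{m/2}}.
\end{gather*}
In particular $\A$ and $\A^1$ are algebras, and $H^1\subset\A$. For $\ka\ge1$,
\begin{equation}\label{interp}
\|F\|_{L^\infty}+\|F\|_{H^{1/2}}\les\ka^{1/2}\|F\|_{L^2}+\ka^{-1/2}\|\dx F\|_{L^2}.
\end{equation}
We denote by $\rho_\eps$ a smooth, even, non-negative mollifier in $x$. Smooth maps are dense in $H^{m/2}(\T;\G)$: one mollifies and projects onto $\G$, and both operations respect \eqref{twist}. See \cite{BN} for the case $m=1$.

Let $\LL_\ka=\ka(\ka+\dx)^{-1}$. We measure the high frequencies of $F$ by the seminorm
\[
\omega_\ka(F)=\|F-\LL_\ka F\|_{L^2}=\Big(\sum_\xi\frac{\xi^2}{\ka^2+\xi^2}\|F_\xi\|_{L^2}^2\Big)^{1/2}.
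\]
It is bounded both by $\|F\|_{L^2}$ and by $\ka^{-1}\|\dx F\|_{L^2}$. Moreover,
\begin{equation}\label{small}
\ka\,\omega_\ka(F)^2\to0\ \text{ as }\ka\to\infty,\ \text{ uniformly on compact subsets of }H^{1/2}.
\end{equation}
For $0<s<1$ and $K\ge1$ we have
\begin{equation}\label{tail}
\int_K^\infty\ka^{2s-1}\omega_\ka(F)^2\,d\ka\sim_s\sum_\xi\frac{\xi^2}{(K^2+\xi^2)^{1-s}}\|F_\xi\|_{L^2}^2 .
\end{equation}
Hence a bounded subset of $L^2$ is precompact in $H^s$ if and only if \eqref{tail} tends to zero uniformly on it as $K\to\infty$.

\subsection{Nonlinearity and notion of solution}
For a $\G$-valued map $S$, let
\[
R_0=S,\qquad R_1=S\,\dx S,\qquad R_2=\dx^2S+\tfrac32S(\dx S)^2,\qquad J(S)=(-i)^mR_m.
\]
Both equations read $\dt S=\dx J(S)$. For $S\in H^{m/2}(\T;\G)$ and $\varphi\in\A$, we interpret
\[
\jb{R_1,\varphi}=\jb{\dx S,\varphi S},\qquad
\jb{R_2,\varphi}=-\jb{\dx S,\dx\varphi}+\tfrac32\jb{S(\dx S)^2,\varphi},
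\]
for $m=1$ and $m=2$ respectively. The first pairing is that of $H^{-1/2}$ with $H^{1/2}$.

\begin{lemma}\label{lm:flux}
For $S\in H^{m/2}(\T;\G)$ and $\varphi\in\A$,
\[
|\jb{J(S),\varphi}|\les\|S\|_{H^{m/2}}\|\varphi\|_{H^{m/2}}+\|S\|_{H^{m/2}}^2\|\varphi\|_{L^\infty}.
\]
If $S_n\to S$ in $H^{m/2}(\T;\G)$, and $\varphi_n$ is bounded in $\A$ and converges to $\varphi$ in distributions, then $\jb{J(S_n),\varphi_n}\to\jb{J(S),\varphi}$.
\end{lemma}

\begin{proof}
The bound follows from the product estimate. For the second claim, $\varphi_n\to\varphi$ in $L^2$ by compactness. If $m=1$, then $\varphi_nS_n$ is bounded in $H^{1/2}$ and so converges weakly there to $\varphi S$, while $\dx S_n\to\dx S$ strongly in $H^{-1/2}$. If $m=2$, then $\varphi_n\to\varphi$ weakly in $H^1$ and uniformly, while $\dx S_n$ converges in $L^2$ and $S_n(\dx S_n)^2$ converges in $L^1$.
\end{proof}

\begin{definition}\label{def:weak}
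A \emph{weak solution} on an interval $\mathcal I\ni0$ is a weakly continuous map $S:\mathcal I\to\HH$ such that $S(t)\in H^{m/2}(\T;\G)$ for almost every $t$, $\|S(t)\|_{H^{m/2}}\in L^2_{\rm loc}(\mathcal I)$, and
\[
\jb{S(t)-S(0),\phi}=-\int_0^t\jb{J(S(t')),\dx\phi}\,dt'
\]
for all $t\in\mathcal I$ and all smooth twisted $\phi$.
\end{definition}

By Lemma~\ref{lm:flux}, every $\G$-valued distributional solution in $L^2_{\rm loc}H^{m/2}$ has such a representative. The mollification $S^\eps=\rho_\eps*S$ of a weak solution is locally absolutely continuous with values in $\HH$, and for almost every $t$,
\begin{equation}\label{moll}
\jb{\dt S^\eps,\phi}=-\jb{J(S),\dx(\rho_\eps*\phi)}\qquad\text{for all }\phi\in L^2.
\end{equation}

\subsection{Auxiliary results}
For $F\in\HH$ and $\ld\in\R$, let $\TT(x,y)$ solve $\dx\TT=\frac\ld2F\TT$ with $\TT(y,y)=I$. Define the monodromy and the covariant derivative by
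\[
M(x)=M(x;\ld,F)=h\,\TT(x+2\pi,x),\qquad \D_\ld=\dx-\tfrac\ld2[F,\cdot\,].
\]
Since $\TT(x+2\pi,y+2\pi)=h^{-1}\TT(x,y)h$, the function $M$ is twisted and
\[
M(x)=\TT(x,0)M(0)\TT(x,0)^{-1},\qquad \D_\ld M=0,\qquad M(x)^n=h^n\TT(x+2\pi n,x).
\]
The map $F\mapsto M$ is smooth from $\HH$ to $H^1$, and bounded on bounded sets. We write $D$ for the derivative in $F$. The numbers $\tr M^j$ do not depend on $x$, and variation of constants gives
\begin{equation}\label{gradtr}
D(\tr M^j)[\zeta]=\tfrac{j\ld}2\jb{M^j,\zeta}.
\end{equation}
Two elements of $\HH$ are \emph{isospectral} if $\tr M^j$ is the same for both, for all $j\ge1$ and $\ld\in\R$. Their monodromies then have the same eigenvalues.

\begin{lemma}\label{lm:lax}
If $\zeta\in\HH$ and $V\in H^1$ satisfy $\frac\ld2\zeta=\D_\ld V$, then $DM[\zeta]=[V,M]$.
\end{lemma}

\begin{proof}
The function $Z=V(x)\TT(x,y)-\TT(x,y)V(y)$ vanishes at $x=y$ and solves $\dx Z=\frac\ld2FZ+\frac\ld2\zeta\TT$. Hence $Z=D\TT[\zeta]$. It remains to use $hV(x+2\pi)=V(x)h$.
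\end{proof}

Now let $F=S$ be smooth and $\G$-valued. Differentiating $S^2=I$ shows that $S$ anticommutes with $\dx S$, and that $S\dx^2S+(\dx^2S)S=-2(\dx S)^2$. Therefore $R_j^*=(-1)^jR_j$ and
\begin{equation}\label{recursion}
\begin{gathered}
\dx R_0=\tfrac12[S,R_1],\qquad \dx R_1=\tfrac12[S,R_2],\\
SR_1+R_1S=0,\qquad SR_2+R_2S+R_1^2=0.
\end{gathered}
\end{equation}
The first line yields the Lax pair
\begin{equation}\label{laxX}
\tfrac\ld2\dx J(S)=\D_\ld V(\ld),\qquad V(\ld)=\tfrac{(-i)^m}2\sum_{j=0}^m\ld^{m+1-j}R_j.
\end{equation}

\section{Conservation laws and compactness}\label{sec:cons}

In this section $S$ is a measurable twisted $\G$-valued map, $\ld=\ka\ge1$, and $\omega=\omega_\ka(S)$.

\subsection{A coercive spectral invariant}
Let $\mu_1,\dots,\mu_d$ be the eigenvalues of $M(0;\ka,S)$, in order of decreasing modulus. We define the spectral invariant
\[
\alpha(\ka;S)=\pi k\ka-\log|\mu_1\cdots\mu_k|.
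\]

Let $\psi$ be a matrix whose columns are independent solutions of \eqref{lax}. Let $\Pi=\psi(\psi^*\psi)^{-1}\psi^*$ be the orthogonal projection onto their span, and $N=2\Pi-I$. Then $\dx\Pi=\frac\ka2(S\Pi+\Pi S-2\Pi S\Pi)$, that is,
\begin{equation}\label{ric}
\dx N=\tfrac\ka2(S-NSN).
\end{equation}
Conversely, by uniqueness, every solution of \eqref{ric} starting from a Hermitian involution arises in this way. Since $S-NSN=(S-N)-N(S-N)N$ and $S^2=N^2=I$, we have
\begin{equation}\label{ric2}
|\dx N|\le\ka|S-N|,\qquad \dx N=\ka(S-N)+\tfrac\ka2(S-N)^2N.
\end{equation}
If $\psi$ has $k$ columns, then $N\in\G$ and $|S-N|^2=4k-4\tr(S\Pi)$. Thus
\begin{equation}\label{vol}
\dx\log\sqrt{\det(\psi^*\psi)}=\tfrac\ka2\tr(S\Pi)=\tfrac{k\ka}2-\tfrac\ka8|S-N|^2.
\end{equation}

\begin{proposition}\label{prop:alpha}
There is a twisted $\G$-valued solution $N$ of \eqref{ric} such that
\begin{equation}\label{lower}
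\alpha(\ka;S)=\tfrac\ka8\|S-N\|_{L^2}^2\ge\tfrac1{32}\ka\omega^2.
\end{equation}
If $\ka\omega^2\le\frac1{16}$, then also $\alpha(\ka;S)\le\frac12\ka\omega^2$, and hence $\|S-N\|_{L^2}\le2\omega$.
\end{proposition}

\begin{proof}
By Schur triangularization, $M(0)$ has a $k$-dimensional invariant subspace $E$ on which its eigenvalues are $\mu_1,\dots,\mu_k$. The subspaces $E(x)=\TT(x,0)E$ satisfy $E(x+2\pi)=h^{-1}E(x)$, so the corresponding $N$ is twisted. Integrating \eqref{vol} over a period gives the equality in \eqref{lower}. The inequality follows from
\[
\omega_\ka(S)\le\|S-N\|_{L^2}+\ka^{-1}\|\dx N\|_{L^2}\le2\|S-N\|_{L^2}.
\]

For the upper bound, let $r=|S-\LL_\ka S|$, so that $\|r\|_{L^2}=\omega$. Choose $x_0$ with $S(x_0)\in\G$ and $r(x_0)\le\omega$. Let $\widetilde N$ solve \eqref{ric} with $\widetilde N(x_0)=S(x_0)$, and put $W=\widetilde N-\LL_\ka S$. Since $\dx\LL_\ka S=\ka(S-\LL_\ka S)$, equation \eqref{ric2} gives
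\[
\dx W=-\ka W+\tfrac\ka2(S-\widetilde N)^2\widetilde N,\qquad |S-\widetilde N|^2\le2r^2+2|W|^2.
\]
As long as $|W|\le\frac12$, it follows that
\begin{equation}\label{W}
\dx|W|\le-\tfrac\ka2|W|+\ka r^2,
\end{equation}
and so $|W|\le\omega+(1-e^{-\pi})^{-1}\ka\omega^2<\frac12$. By continuity, \eqref{W} holds for almost every $x\ge x_0$. Integrating it over $n$ periods gives $\int|W|^2\le\frac12\int|W|\le n\omega^2+\omega$. Hence
\[
\int_{x_0}^{x_0+2\pi n}|S-\widetilde N|^2dx\le4n\omega^2+2\omega.
\]
By \eqref{vol}, the $k$-th exterior power of the monodromy then satisfies
\[
\log\|\Lambda^kM(x_0)^n\|\ge n\big(\pi k\ka-\tfrac12\ka\omega^2\big)-\tfrac14\ka\omega .
\]
The spectral radius of $\Lambda^kM(x_0)$ is $|\mu_1\cdots\mu_k|$. Dividing by $n$ and letting $n\to\infty$ completes the proof.
\end{proof}

\subsection{Splitting the monodromy}
Let $\Omega_\ka\subset\HH$ be the open set of those $F$ for which $M(0;\ka,F)$ has no eigenvalue of modulus one. Put $\sgn z=1$ for $|z|>1$ and $\sgn z=-1$ for $|z|<1$. For $F\in\Omega_\ka$, we use the holomorphic functional calculus to define
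\[
R(\pm\ka;F)=\pm\sgn M(\,\cdot\,;\pm\ka,F).
\]
These are smooth maps from $\Omega_\ka$ to $H^1$. They play the role of the diagonal Green's function in \cite{KV}. Since $M(-\ka)=(M(\ka)^*)^{-1}$, for $\nu=\pm\ka$ we have
\begin{equation}\label{R}
R(\nu)^2=I,\qquad \dx R(\nu)=\tfrac\nu2[F,R(\nu)],\qquad R(-\nu)=R(\nu)^*.
\end{equation}

\begin{lemma}\label{lm:R}
There is $c_0>0$ such that, if $\ka\omega^2\le c_0$, then $S\in\Omega_\ka$ and $R=R(\ka;S)$ satisfies
\begin{equation}\label{Rest}
\|R-S\|_{L^2}+\ka^{-1}\|\dx R\|_{L^2}\les\omega.
\end{equation}
\end{lemma}

\begin{proof}
Let $N$ be given by Proposition~\ref{prop:alpha}. Applying the same proposition to $S(-x)$, which has twist $h^{-1}$, and reflecting back, we obtain a twisted $\G$-valued $N'$ with
\[
\dx N'=-\tfrac\ka2(S-N'SN'),\qquad\|S-N'\|_{L^2}\le2\omega.
\]
Both $N$ and $-N'$ are twisted solutions of \eqref{ric}. So the ranges $E^+$ of $I+N$ and $E^-$ of $I-N'$ are transported by \eqref{lax} and are invariant under $M$. Their dimensions are $k$ and $d-k$. For a non-zero solution $\psi$ of \eqref{lax},
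\[
\dx\log|\psi|\ge\tfrac\ka2(1-|S-N|)\ \text{ in }E^+,\qquad
\dx\log|\psi|\le-\tfrac\ka2(1-|S-N'|)\ \text{ in }E^-.
\]
Integrating over a period, we see that the eigenvalues of $M$ lie outside the unit circle on $E^+$ and inside it on $E^-$. Hence $S\in\Omega_\ka$ and $R=\pm I$ on $E^\pm$.

By \eqref{interp} and \eqref{ric2}, $\|N-N'\|_{L^\infty}\les\ka^{1/2}\omega$, so $\|N-N'\|_{L^\infty}\le1$ if $c_0$ is small. Adding the identities $R(I+N)=I+N$ and $R(I-N')=N'-I$, we get
\begin{equation}\label{RN}
R=(N+N')(2I+N-N')^{-1}.
\end{equation}
Thus $|R-S|\les|S-N|+|S-N'|$. Finally, $\dx R=\frac\ka2[S,R-S]$.
\end{proof}

The next lemma shows that the classical expansion of $R$ remains valid at the lowest regularity at which we have defined its coefficients.

\begin{lemma}\label{lm:exp}
Let $\varphi$ be smooth and twisted. As $\nu\to\pm\infty$,
\begin{equation}\label{exp}
\jb{R(\nu;S),\varphi}=\sum_{j=0}^m\nu^{-j}\jb{R_j,\varphi}+o(|\nu|^{-m}),
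\end{equation}
uniformly for $S$ in compact subsets of $H^{m/2}(\T;\G)$. Moreover, for $S\in H^1(\T;\G)$,
\begin{equation}\label{energy}
\lim_{\ka\to\infty}8\ka\,\alpha(\ka;S)=\|\dx S\|_{L^2}^2.
\end{equation}
\end{lemma}

\begin{proof}
By taking adjoints, we may assume that $\nu=\ka>0$. All the limits below are uniform on compact sets. By \eqref{small}, Lemma~\ref{lm:R} applies for large $\ka$. Put $B=\ka(R-S)$. From $R^2=S^2=I$ we get $SB+BS=-\ka^{-1}B^2$. Together with $\dx R=\frac12[S,B]$, this gives
\begin{equation}\label{B}
B=S\,\dx R-\tfrac1{2\ka}SB^2.
\end{equation}

\smallskip\noindent\textbf{Case 1: $m=1$.}
By \eqref{Rest} and \eqref{interp}, $\|R-\LL_\ka S\|_{H^{1/2}}\les\ka^{1/2}\omega\to0$. So $R\to S$ in $H^{1/2}$, and $\jb{\dx R,\varphi S}\to\jb{R_1,\varphi}$. The last term in \eqref{B} has $L^1$ norm $O(\ka\omega^2)$, which tends to zero. This proves \eqref{exp}.

\smallskip\noindent\textbf{Case 2: $m=2$.}
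Now $\omega\les\ka^{-1}$. Thus $\|S-N\|_{L^2}\les\ka^{-1}$ and $\|\dx(S-N)\|_{L^2}\les1$, whence $\|S-N\|_{L^\infty}\les\ka^{-1/2}$. It follows that $\ka(S-N)^2N\to0$ in $L^2$. By \eqref{ric2},
\[
N=\LL_\ka S+\tfrac12\LL_\ka\big((S-N)^2N\big)\longrightarrow S\quad\text{in }H^1.
\]
Using \eqref{ric2} again, $\ka(S-N)\to\dx S$ in $L^2$. With \eqref{lower}, this proves \eqref{energy}.

In the same way $N'\to S$ in $H^1$, and so $R\to S$ in $H^1$ by \eqref{RN}. In particular $\ka^{-1}B\to0$ in $L^\infty$. Since $B$ is bounded in $L^2$, \eqref{B} shows that $B\to R_1$ in $L^2$. We now insert $R=S+\ka^{-1}B$ into \eqref{B} and obtain, in distributions,
\[
\ka(B-R_1)=S\,\dx B-\tfrac12SB^2\longrightarrow S\,\dx R_1-\tfrac12SR_1^2=R_2 .
\]
This is \eqref{exp}.
\end{proof}

\subsection{Isospectral sets}
For $\K\subset H^{1/2}(\T;\G)$, let $\K^*$ be the set of all measurable twisted $\G$-valued maps which are isospectral to some element of $\K$.

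\begin{proposition}\label{prop:compact}
Let $\frac12\le s\le1$. If $\K$ is compact in $H^s(\T;\G)$, then so is $\K^*$.
\end{proposition}

\begin{proof}
The set $\K^*$ is closed in $L^2$, because $\K$ is compact and $M$ is continuous on $\HH$. By \eqref{small}, there is $\ka_0$ such that $\ka\omega_\ka(S)^2\le\frac1{16}$ for $S\in\K$ and $\ka\ge\ka_0$. Let $S'\in\K^*$ be isospectral to $S\in\K$. We apply the lower bound of Proposition~\ref{prop:alpha}, which needs no smallness, to $S'$, and the upper bound to $S$. This gives
\begin{equation}\label{apriori}
\omega_\ka(S')\le4\,\omega_\ka(S)\qquad\text{for all }\ka\ge\ka_0.
\end{equation}
For $s<1$ the claim follows from \eqref{tail}.

Let $s=1$. Multiplying \eqref{apriori} by $\ka$ and letting $\ka\to\infty$ shows that $S'\in H^1$. Then $\|\dx S'\|_{L^2}=\|\dx S\|_{L^2}$ by \eqref{energy}. Given $S_n'\in\K^*$ isospectral to $S_n\in\K$, we pass to a subsequence along which $S_n\to S$ strongly and $S_n'\to S'$ weakly in $H^1$. The limits are isospectral, so $\|\dx S_n'\|_{L^2}\to\|\dx S\|_{L^2}=\|\dx S'\|_{L^2}$. Hence $S_n'\to S'$ strongly.
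\end{proof}

\begin{proposition}\label{prop:weak}
Let $S$ be a weak solution on $\mathcal I$ with $S(0)=S_0\in H^{m/2}(\T;\G)$. Then $S(t)\in\{S_0\}^*$ for all $t\in\mathcal I$, and $S\in C(\mathcal I;H^{m/2})$.
\end{proposition}

\begin{proof}
Fix $\ld\ne0$ and $j\ge1$, and write $\Theta(F)=\dx(M^j)=\frac\ld2[F,M^j]$. For $F$ in a bounded subset of $L^\infty$, the function $M^j$ is bounded in $H^1$, so
\begin{equation}\label{Theta}
\|\Theta(F)\|_{L^\infty}\les1,\qquad\|\Theta(F)\|_{H^{m/2}}\les\|F\|_{H^{m/2}}.
\end{equation}
We claim that
\begin{equation}\label{orth}
\jb{J(F),\Theta(F)}=0\qquad\text{for all }F\in H^{m/2}(\T;\G).
\end{equation}
For smooth $F$, this follows from \eqref{gradtr}, \eqref{laxX} and Lemma~\ref{lm:lax}. The general case follows by density, using \eqref{Theta} and Lemma~\ref{lm:flux}.

Let $f=\tr M^j$. By \eqref{gradtr} and \eqref{moll},
\[
f(S^\eps(t))-f(S^\eps(0))=-\tfrac{j\ld}2\int_0^t\jb{J(S),\rho_\eps*\Theta(S^\eps)}\,dt'.
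\]
By \eqref{Theta} and Lemma~\ref{lm:flux}, the integrand is $O(\|S(t')\|_{H^{m/2}}^2)$ uniformly in $\eps$, and for almost every $t'$ it converges to $\jb{J(S),\Theta(S)}=0$. Dominated convergence gives $f(S(t))=f(S_0)$.

Thus $S(t)\in\{S_0\}^*$ for almost every $t$. This set is compact in $H^{m/2}$ and $S$ is weakly continuous. So the inclusion holds for every $t$, and $S$ is continuous in $H^{m/2}$.
\end{proof}

\section{The regularized flows}\label{sec:flows}

In this section $\ka\ge1$ is fixed, and constants may depend on it. On $\Omega=\Omega_\ka\cap\Omega_{2\ka}$, we define
\[
J_\ka(F)=\sum_{\nu\in\{\pm\ka,\pm2\ka\}}c_\nu R(\nu;F),\qquad
A(F)=\frac12\sum_\nu\nu c_\nu R(\nu;F),
\]
where
\[
c_{\pm\ka}=\mp\tfrac i2\ka,\ \ c_{\pm2\ka}=0\quad(m=1),\qquad
c_{\pm\ka}=-\tfrac23\ka^2,\ \ c_{\pm2\ka}=\tfrac23\ka^2\quad(m=2).
\]
These coefficients are $O(\ka^m)$. They satisfy $\sum c_\nu\nu^{-j}=0$ for $0\le j<m$, and $\sum c_\nu\nu^{-m}=(-i)^m$. By Lemma~\ref{lm:exp}, for every smooth twisted $\varphi$,
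\begin{equation}\label{Jconv}
\lim_{\ka\to\infty}\jb{J_\ka(S)-J(S),\varphi}=0\quad\text{uniformly on compact subsets of }H^{m/2}(\T;\G).
\end{equation}
Since $c_{-\nu}=\overline{c_\nu}$, we have $A^*=-A$. By \eqref{R},
\[
Y(F):=\dx J_\ka(F)=[F,A(F)]
\]
is a smooth vector field on the open set $\Omega\subset\HH$. Let $\Psi_\tau=\Psi^\ka_\tau$ be its maximal flow. It is a smooth map on an open set $\mathcal U\subset\R\times\Omega$. Note that $F$ is not required to be $\G$-valued. This will allow us to apply $\Psi_\tau$ to mollified solutions.

\begin{lemma}\label{lm:flow}
{\rm(i)} We have $\Psi_\tau F=G^{-1}FG$, where $G\in H^1$ is unitary and depends continuously on $(\tau,F)\in\mathcal U$.

{\rm(ii)} $\Psi_\tau F$ is isospectral to $F$.

{\rm(iii)} If $F$ is smooth, then $(\Psi_\tau F)(x)$ is smooth in $(\tau,x)$.

{\rm(iv)} If $\K$ is compact in $H^{m/2}(\T;\G)$ and $\ka$ is large, then $\R\times\K^*\subset\mathcal U$ and $\Psi_\tau\K^*\subset\K^*$.
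\end{lemma}

\begin{proof}
For (i), solve $\partial_\tau G=G\,A(\Psi_\tau F)$ with $G|_{\tau=0}=I$ in the algebra $H^1$. Then $G^{-1}FG$ and $\Psi_\tau F$ solve the same linear equation.

By \eqref{R}, $\D_\ld R(\nu)=(1-\ld/\nu)\dx R(\nu)$. So, for $\ld\notin\{\pm\ka,\pm2\ka\}$,
\begin{equation}\label{laxY}
\tfrac\ld2Y=\D_\ld\widetilde V(\ld),\qquad\widetilde V(\ld)=\sum_\nu\frac{c_\nu\ld\nu}{2(\nu-\ld)}R(\nu).
\end{equation}
Lemma~\ref{lm:lax} and continuity in $\ld$ give (ii).

The flow commutes with translations. If $F$ is smooth, then $(\tau,y)\mapsto(\Psi_\tau F)(\cdot+y)=\Psi_\tau(F(\cdot+y))$ is therefore smooth with values in $L^2$. This gives (iii).

Lastly, for large $\ka$ the set $\K^*$ is a compact subset of $\Omega$, by Proposition~\ref{prop:compact}, \eqref{small} and Lemma~\ref{lm:R}. By (i) and (ii), trajectories cannot leave it. This gives (iv).
\end{proof}

Fix a smooth $\phi\in\HH$. For $(\tau,F)\in\mathcal U$, let $\Gamma(\tau,F)\in\HH$ be the gradient of $F\mapsto\jb{\Psi_\tau F,\phi}$:
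\[
\jb{\zeta,\Gamma(\tau,F)}=\jb{D\Psi_\tau(F)[\zeta],\phi},\qquad\zeta\in\HH.
\]
The map $\Gamma:\mathcal U\to\HH$ is continuous. The following gain of one derivative is the key to unconditional uniqueness.

\begin{proposition}\label{prop:grad}
Let $\mathcal C$ be compact in $\HH$ and bounded in $\A$, with $[-T,T]\times\mathcal C\subset\mathcal U$. Then $\Gamma$ is bounded in $\A^1$ on $[-T,T]\times\mathcal C$.
\end{proposition}

\begin{proof}
We first show that $DR$ is symmetric. Let $R=R(\nu;F)$, and extend $DR$ complex-linearly from $\HH$ to $L^2$. Differentiating \eqref{R}, we find that $\chi=DR[\zeta]$ satisfies
\begin{equation}\label{chi}
\D_\nu\chi=\tfrac\nu2[\zeta,R],\qquad R\chi R=-\chi.
\end{equation}
Let $\chi'=DR[\zeta']$. Since $\D_\nu$ is a derivation and $\D_\nu R=0$,
\begin{align*}
0=\int_0^{2\pi}\tr\D_\nu(\chi R\chi')\,dx
&=\tfrac\nu2\jb{\zeta-R\zeta R,\chi'}+\tfrac\nu2\jb{\chi,R\zeta'R-\zeta'}\\
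&=\nu\jb{\zeta,\chi'}-\nu\jb{\chi,\zeta'}.
\end{align*}
So $DR$, and hence $DA$, is symmetric. As $DY[\zeta]=[\zeta,A]+[F,DA[\zeta]]$, the transpose of $DY(F)$ is
\begin{equation}\label{transpose}
DY(F)^{\top}\eta=[A,\eta]+DA\big[\,[\eta,F]\,\big].
\end{equation}

By Lemma~\ref{lm:flow}(i), the set $\mathcal C'=\{\Psi_\tau F:|\tau|\le T,\ F\in\mathcal C\}$ is compact in $\Omega$ and bounded in $\A$. On this set, $\|R\|_{H^1}\les1$ and $\|DR[\zeta]\|_{H^1}\les\|\zeta\|_{L^2}$. Since $\A$ is an algebra containing $H^1$, the differential equations in \eqref{R} and \eqref{chi} improve these bounds to
\[
\|R\|_{\A^1}\les1,\qquad\|DR[\zeta]\|_{\A^1}\les\|\zeta\|_{\A}.
\]
By \eqref{transpose}, $\|DY(F)^\top\eta\|_{\A^1}\le C\|\eta\|_{\A^1}$ uniformly for $F\in\mathcal C'$.

Now $\Gamma(\tau,F)=\eta(0)$, where $\eta$ solves the linear equation
\[
\partial_\theta\eta=-DY(\Psi_\theta F)^\top\eta,\qquad\eta(\tau)=\phi,
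\]
in $\HH$. The closed balls of $\A^1$ are convex and closed in $L^2$. We may therefore estimate the Picard iterates in $\A^1$ and pass to the limit. This gives $\|\Gamma(\tau,F)\|_{\A^1}\le e^{CT}\|\phi\|_{\A^1}$.
\end{proof}

We can now state the commutation of the two flows in a form which makes sense for rough maps.

\begin{proposition}\label{prop:comm}
Let $S\in H^{m/2}(\T;\G)$ and $[-T,T]\times\{S\}\subset\mathcal U$. Then, for $|\tau|\le T$,
\begin{equation}\label{comm}
\jb{J(S),\dx\Gamma(\tau,S)}=\jb{J(\Psi_\tau S),\dx\phi}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $S$ is smooth. In this case the argument is the classical one with generating series; see \cite{FT}. All quantities are evaluated along the smooth $\G$-valued curve $\Psi_\tau S$, and are regarded as series in $\ld^{-1}$. By \eqref{recursion}, $\mathbf R=R_0+\ld^{-1}R_1+\ld^{-2}R_2$ satisfies
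\begin{equation}\label{formal}
\D_\ld\mathbf R=O(\ld^{-2}),\qquad\mathbf R^2=I+O(\ld^{-3}).
\end{equation}
By \eqref{laxY}, the derivation $\partial_\tau-[\widetilde V(\ld),\cdot\,]$ commutes with $\D_\ld$. Moreover,
\[
\widetilde V(\ld)=-\frac12\sum_\nu c_\nu\sum_{l\ge0}\nu^{l+1}\ld^{-l}R(\nu).
\]
Let $\mathbf Z=\partial_\tau\mathbf R-[\widetilde V,\mathbf R]=\sum_{j\ge0}\ld^{-j}Z_j$. Applying the derivation to \eqref{formal} gives
\[
\D_\ld\mathbf Z=O(\ld^{-2}),\qquad\mathbf R\mathbf Z+\mathbf Z\mathbf R=O(\ld^{-3}).
\]
Let $j\le2$, and suppose that $Z_l=0$ for $l<j$. These relations show that $Z_j$ both commutes and anticommutes with the invertible matrix $R_0$. So $Z_j=0$. By induction $Z_m=0$, which means
\[
\partial_\tau J=\sum_\nu c_\nu[V(\nu),R(\nu)],
\]
with $V$ as in \eqref{laxX}.

On the other hand, let $X=\dx J$. By \eqref{laxX} and Lemma~\ref{lm:lax}, $DM(\nu)[X]=[V(\nu),M(\nu)]$. Since the functional calculus commutes with conjugation, $DR(\nu)[X]=[V(\nu),R(\nu)]$. We conclude that $\partial_\tau X=DY[X]$. Thus $X(\Psi_\tau S)$ solves the linearized equation, and so
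\[
X(\Psi_\tau S)=D\Psi_\tau(S)[X(S)].
\]
Pairing with $\phi$ and integrating by parts gives \eqref{comm}.

In general, take smooth $\G$-valued $S_n\to S$ in $H^{m/2}$. For large $n$ we have $[-T,T]\times\{S_n\}\subset\mathcal U$. By Lemma~\ref{lm:flow}(i), $\Psi_\tau S_n\to\Psi_\tau S$ in $H^{m/2}$. By Proposition~\ref{prop:grad}, $\dx\Gamma(\tau,S_n)$ is bounded in $\A$, and it converges in distributions to $\dx\Gamma(\tau,S)$. Lemma~\ref{lm:flux} allows us to pass to the limit on both sides of \eqref{comm}.
\end{proof}

\section{Proof of Theorems~\ref{th:SM} and \ref{th:GM}}\label{sec:main}

Let $\frac m2\le s\le1$, let $\K$ be compact in $H^s(\T;\G)$, and let $\ka$ be so large that Lemma~\ref{lm:flow}(iv) applies. For smooth $\phi\in\HH$, set
\[
\delta_\ka(\phi)=\sup_{F\in\K^*}|\jb{J_\ka(F)-J(F),\dx\phi}|.
\]
By Proposition~\ref{prop:compact} and \eqref{Jconv}, $\delta_\ka(\phi)\to0$ as $\ka\to\infty$. Since $\K^*$ is compact in $H^s$, its $H^s$ topology is generated by countably many of the functionals $\jb{\cdot,\phi}$.

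\begin{proposition}\label{prop:key}
Let $S$ be a weak solution on $\mathcal I$ with $S(0)=S_0\in\K$. Then, for all $T\in\mathcal I$,
\begin{equation}\label{key}
|\jb{S(T)-\Psi^\ka_TS_0,\phi}|\le|T|\,\delta_\ka(\phi).
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:weak}, $S$ takes values in $\K^*$. For small $\eps_0$, the set
\[
\mathcal C=\K^*\cup\{\rho_\eps*F:\ F\in\K^*,\ 0<\eps\le\eps_0\}
\]
is compact in $\HH$, is bounded in $\A$, and satisfies $[-|T|,|T|]\times\mathcal C\subset\mathcal U$. For $\eps\le\eps_0$, the chain rule and \eqref{moll} give, for almost every $t$ between $0$ and $T$,
\[
\frac d{dt}\jb{\Psi_{T-t}S^\eps(t),\phi}
=\jb{J_\ka(\Psi_{T-t}S^\eps(t)),\dx\phi}-\jb{J(S(t)),\rho_\eps*\dx\Gamma(T-t,S^\eps(t))}.
\]
By Proposition~\ref{prop:grad}, the test function in the last term is bounded in $\A$, uniformly in $t$ and $\eps$. It converges in distributions as $\eps\to0$. By Lemma~\ref{lm:flux} and Proposition~\ref{prop:comm}, the last pairing is bounded and converges to
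\[
\jb{J(S(t)),\dx\Gamma(T-t,S(t))}=\jb{J(\Psi_{T-t}S(t)),\dx\phi}.
\]
Integrating in $t$ and letting $\eps\to0$, we obtain
\[
\jb{S(T)-\Psi_TS_0,\phi}=\int_0^T\jb{(J_\ka-J)(\Psi_{T-t}S(t)),\dx\phi}\,dt.
\]
Since $\Psi_{T-t}S(t)\in\K^*$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:SM} and \ref{th:GM}]
\emph{Existence.} Let $S_0\in\K$ and $S^\ka(t)=\Psi_t^\ka S_0\in\K^*$. Then
\begin{equation}\label{approx}
\jb{S^\ka(t)-S_0,\phi}=-\int_0^t\jb{J_\ka(S^\ka(t')),\dx\phi}\,dt'.
\end{equation}
By Lemma~\ref{lm:flux} and $\delta_\ka(\phi)\to0$, the integrand is bounded uniformly for large $\ka$. By the Arzel\`a-Ascoli theorem, a sequence $S^{\ka_n}$ with $\ka_n\to\infty$ converges in $H^s$, locally uniformly in time, to some $S\in C(\R;\K^*)$. The same two facts allow us to pass to the limit in \eqref{approx}. So $S$ is a global weak solution.

\emph{Uniqueness.} By \eqref{key}, every weak solution with datum $S_0$ is equal at time $T$ to the weak limit of $\Psi^\ka_TS_0$.

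\emph{Continuity and compactness.} By \eqref{key}, the function $(t,S_0)\mapsto\jb{S(t),\phi}$ is a locally uniform limit of continuous functions on $\R\times\K$. All the orbits lie in the compact set $\K^*$. So $(t,S_0)\mapsto S(t)$ is continuous from $\R\times\K$ to $H^s$. Taking for $\K$ a convergent sequence together with its limit gives continuity on $\R\times H^s(\T;\G)$. Finally, for $s=1$ the energy is constant on $\{S_0\}^*$ by \eqref{energy}.
\end{proof}

\begin{remark}\label{rm:sharp}
For the sphere, \eqref{GM} is ill-posed in $H^s$ for every $s<1$. Indeed, let $S_0\in H^1(\T;\G)$ be non-constant. By adding a small and rapid oscillation, choose $S_{0,n}\to S_0$ weakly in $H^1$, hence strongly in $H^s$, with
\[
\|\dx S_{0,n}\|_{L^2}^2\to\|\dx S_0\|_{L^2}^2+c,\qquad c>0.
\]
Suppose that the solutions $S_n$ converge in distributions on $(0,T)\times\R$ to the solution $S$. They are bounded in $H^1$ and uniformly Lipschitz in time with values in $H^{-2}$, so they converge uniformly. Along a subsequence, $|\dx S_n|^2$ converges weakly to $|\dx S|^2+\mathfrak m$, for a measure $\mathfrak m\ge0$ on $(0,T)\times\T$. By conservation of energy, the time marginal of $\mathfrak m$ is $c\,dt$.

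For $d=2$ we have $(\dx S)^2=\frac12|\dx S|^2I$. Passing to the limit in \eqref{GM} therefore gives $\dx(S\mathfrak m)=0$. So $S\mathfrak m$, and with it its total variation $\sqrt2\,\mathfrak m$, is invariant under translations in $x$. Hence $\mathfrak m=\frac c{2\pi}\,dx\,dt$ and $\dx S=0$. This contradicts the conservation of energy.
\end{remark}

\section{Proof of Theorem~\ref{th:mkdv2}}\label{sec:mkdv2}

\subsection{Non-uniqueness}
Let $\mathcal P$ be the space of trigonometric polynomials in $x$ with coefficients in $C_c^\infty((0,1))$. For $v\in\mathcal P$, let
\[
\|v\|_*=\sum_n\jb n^{-4}\sup_t|\ft v(t,n)|,\qquad\mathcal E(v)=\dt v+\dx^3v\mp\mathcal N(v).
\]
We regard the last term in \eqref{series} as the contribution of the triple $(n,n,n)$, and define the majorant
\[
\mathbf N(v)=\sum\jb{n_1-n_2+n_3}^{-4}|n_1|\prod_{l=1}^3\sup_t|\ft v(t,n_l)|.
\]
Here the sum runs over all the triples which occur in \eqref{series}.

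\begin{lemma}\label{lm:step}
Let $v\in\mathcal P$ and $0<\delta<1$. There is $w\in\mathcal P$, with frequencies disjoint from those of $v$, such that $|\ft w(t,n)|\le\delta\jb n^{-1+\delta}$ and
\[
\|\mathcal E(v+w)\|_*\le\delta,\qquad\mathbf N(v+w)\le\mathbf N(v)+\|\mathcal E(v)\|_*+\delta.
\]
\end{lemma}

\begin{proof}
Let $f=\mathcal E(v)$, and let $[-K,K]$, $K\ge1$, contain the frequencies of $v$ and $f$. Choose $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$ and $\chi f=f$. Implicit constants may depend on $v$ and $\chi$. For integers $L>10K$ and $Q\ge1$, set
\[
I_a=[aQ,(a+1)Q)\cap\Z,\qquad e_a(x)=\frac1Q\sum_{j\in I_a}e^{ijLx},\qquad
\beta=\frac L{Q^3}\sum_{\substack{j\in I_2,\ j'\in I_6\\ j+j'\in I_8}}(j+j').
\]
The last sum has $Q(Q+1)/2$ terms, so $\beta\sim L$. We take
\[
w=\pm(i\beta)^{-1}f\,e_2+\chi\,(e_6+e_8).
\]
Then $|\ft w|\les Q^{-1}$, the frequencies of $w$ have size $\sim LQ$, and $\|(\dt+\dx^3)w\|_*\les L^{-1}$.

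Every frequency of $v+w$ can be written uniquely as $jL+l$ with $|l|\le K$, and $j=0$ exactly for the frequencies of $v$. Consider the terms of \eqref{series} for $v+w$ in which $r\ge1$ of the factors come from $w$. Write $n_i=j_iL+l_i$ and $j_0=j_1-j_2+j_3$. We estimate their contribution to $\mathbf N(v+w)$, which also bounds their $\|\cdot\|_*$ norm.

\smallskip\noindent\textbf{Case 1: $j_0\ne0$.}
For fixed $j_0$ there are $O(Q^{r-1})$ terms, each of size $O(LQ^{1-r})$, and the weight is $O(|j_0L|^{-4})$. The total is $O(L^{-3})$.

\smallskip\noindent\textbf{Case 2: $j_0=0$ and $r\le2$.}
Then $r=2$, and $j_2\neq0$ equals $j_1$ or $j_3$. If $j_2\in I_6\cup I_8$, then $n_2$ equals $n_1$ or $n_3$, and the term has been removed by the renormalization. If $j_2\in I_2$, there are $O(Q)$ terms of size $O(LQ\cdot(LQ)^{-2})$. The total is $O(L^{-1})$.

\smallskip\noindent\textbf{Case 3: $j_0=0$ and $r=3$.}
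Then $j_2\in I_8$, and one of $j_1,j_3$ lies in $I_2$ and the other in $I_6$. All such triples occur in \eqref{series}. Adding the two orders, their contribution at frequency $l$ is
\[
\pm\frac{\ft f(l)}{\beta Q^3}\sum_{\substack{j\in I_2,\ j'\in I_6\\ j+j'\in I_8}}\big((j+j')L+l\big)=\pm\big(1+O(L^{-1})\big)\ft f(l).
\]
This cancels $f$ in $\mathcal E(v+w)$, up to $O(L^{-1})$. Since $n_1>0$ in all these terms, they contribute at most $(1+O(L^{-1}))\|f\|_*$ to $\mathbf N(v+w)$.

\smallskip
All the errors are $O(L^{-1})$, uniformly in $Q$. We first choose $L$ large, and then $Q$ so large that $|\ft w(t,n)|\le\delta\jb n^{-1+\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mkdv2}{\rm(i)}]
Start from a non-zero $v_0\in\mathcal P$. Define $v_j=v_{j-1}+w_j$ by Lemma~\ref{lm:step}, with $\delta=2^{-j}$. Each Fourier coefficient of $v_j$ is eventually independent of $j$. Call the limit $u$. It is non-zero and vanishes for $t\notin(0,1)$. Moreover, $|\ft u(t,n)|\les_\eps\jb n^{-1+\eps}$ for every $\eps>0$, so $u\in C(\R;\FL^{s,p}(\T))$ whenever $s<1-\frac1p$.

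The lemma gives $\mathbf N(u)=\sup_j\mathbf N(v_j)<\infty$. This is the asserted absolute convergence, and it implies $\|\mathcal N(v_j)-\mathcal N(u)\|_*\to0$. Since $\|\mathcal E(v_j)\|_*\to0$, each Fourier coefficient of $u$ satisfies \eqref{mkdv2} in the classical sense. Integrating in time gives the Duhamel formulation.
\end{proof}

\subsection{Uniqueness}
Let $u$ be $C^1$ in time and smooth in space, and let $U$ be as in \eqref{hasimoto}. Put $V=-\dx^2U+2U^3-[U,\dx U]$. Since $U^2=-\frac16|u|^2I$, we have
\begin{equation}\label{curv}
E:=\dt U-\dx V+[U,V]=\dt U+\dx^3U+|u|^2\dx U.
\end{equation}
If $\dx g=Ug$ and $S=g^{-1}\sigma_3g$, then $\sigma_3U=-U\sigma_3$ gives
\begin{equation}\label{frame}
\dx S=2g^{-1}\sigma_3Ug,\qquad R_2=2g^{-1}\sigma_3(\dx U-U^2)g,\qquad\dx R_2=-g^{-1}[\sigma_3,V]g.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:mkdv2}{\rm(ii)}]
We may assume that $\sigma<1$. If $v\in C([0,T];H^\sigma)$ solves the focusing equation \eqref{mkdv2}, then
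\[
u(t,x)=e^{-i\int_0^tP(v)\,dt'}\,v\Big(t,x-\int_0^t\mu(v)\,dt'\Big)
\]
solves \eqref{mkdv} in the same class. Since $\mu(u)=\mu(v)$ and $P(u)=P(v)$, the function $u$ determines $v$. So it suffices to prove uniqueness for \eqref{mkdv}.

Define $U$, $V$ and $E$ from $u^\eps=\rho_\eps*u$. The map $u\mapsto|u|^2\dx u$ is continuous from $H^\sigma$ to $H^{\sigma-1}$. By \eqref{curv}, $E\to0$ in $C([0,T];H^{\sigma-1})$ as $\eps\to0$. Define a unitary $g$ by $g(0,0)=I$, $\dt g=Vg$ on the line $x=0$, and $\dx g=Ug$. Then $B=g^{-1}(\dt g-Vg)$ satisfies
\[
B(t,x)=\int_0^xg^{-1}Eg\,dy.
\]
Here $g$ is bounded in $H^1_{\rm loc}(\R)$, and indicator functions of bounded intervals belong to $H^{1-\sigma}$. Hence $B\to0$ locally uniformly. By \eqref{frame}, the map $S^\eps=g^{-1}\sigma_3g$ and its twist $h^\eps(t)=g(t,0)^{-1}g(t,2\pi)$ satisfy
\[
\dt S^\eps=-\dx R_2(S^\eps)+[S^\eps,B],\qquad\dt h^\eps=h^\eps B(t,2\pi).
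\]
Each $S^\eps(t)$ is conjugate to $S[u^\eps(t)]$ by a constant unitary matrix. So these maps lie in a compact subset of $H^1_{\rm loc}(\R)$, and the equation makes them equicontinuous in time. A subsequence converges in $C([0,T];H^1_{\rm loc}(\R))$ to a weak solution $S$ of \eqref{GM}, with datum $S[u(0)]$ and the twist of this datum. For each $t$, the map $S(t)$ is conjugate to $S[u(t)]$ by a constant unitary matrix.

Let $\widetilde u$ be another solution with the same datum. By Theorem~\ref{th:GM}, it yields the same $S$. So, for fixed $t$, there are unitary solutions of $\dx g=Ug$ and $\dx\widetilde g=\widetilde U\widetilde g$, associated with $u(t)$ and $\widetilde u(t)$, such that $q=\widetilde gg^{-1}$ commutes with $\sigma_3$. In the identity $\dx q=\widetilde Uq-qU$, the left-hand side is diagonal and the right-hand side is off-diagonal. Both sides vanish, and thus $\widetilde u(t)=c(t)u(t)$ with $|c(t)|=1$.

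By \eqref{frame}, the conservation of energy for $S$ gives the conservation of mass for $u$. So either $u=\widetilde u=0$, or $u(t)\ne0$ for all $t$. In the second case $c$ is locally a quotient of Fourier coefficients, hence $C^1$, and \eqref{mkdv} gives $c'(t)u(t)=0$. Therefore $c\equiv1$.

The last assertion of the theorem follows from H\"older's inequality, which gives $\FL^{s,p}(\T)\subset H^\sigma(\T)$ for some $\sigma>\frac12$ when $p\ge2$ and $s>1-\frac1p$.
\end{proof}

\end{document}
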